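\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,geometry,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\X}{\mathcal X}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Quadruple Interaction of Semilinear Waves]{Infinitely Many Fronts from the Quadruple Interaction of Semilinear Conormal Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a semilinear wave equation $\square u=f(y,u)$ in three space dimensions and four conormal waves which meet transversally at a point $q$. For three waves, the theorem of Melrose--Ritter and Bony says that at most one new front appears. We prove that for four waves no finite list of fronts suffices. For every Lorentzian metric and every transversal configuration we construct an infinite sequence of characteristic cones issuing from $q$. The solution is singular on all of them in two situations: for any smooth $f$ and generic conormal waves with $\p_u^3f(q,u(q))\ne0$, and for any elliptic waves, for instance piecewise smooth ones, a generic polynomial $f$ and almost every coupling constant.
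\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the singularities of real solutions $u\in H^s_\loc(\Omega)$, $s>2$, $\Omega\subset\R^4$, of
\begin{equation}\label{eq}
\square u=\chi(y)f(y,u),\qquad u=v\ \text{ outside }J^+(\supp\chi).
\end{equation}
Here $\square$ is a second order operator with real $C^\infty$ coefficients whose principal symbol is given by a Lorentzian metric $g$ of signature $(-,+,+,+)$. We write $I^\pm$ and $J^\pm$ for chronological and causal futures and pasts. The set $\Omega=I^+(q_-)\cap I^-(q_+)$ is a small diamond containing $0$, the function $f$ is real and $C^\infty$, and the real cutoff $\chi\in C_0^\infty(\Omega)$ equals one near $0$.

The incoming wave is $v=v_1+v_2+v_3+v_4$, where $\square v_j=0$ and $v_j$ is conormal to a $C^\infty$ characteristic hypersurface $\Sigma_j$. The four hypersurfaces pass through $0$, and their normals there are linearly independent. Such quadruple points are stable under perturbation, as triple points are in two space dimensions.

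The interaction of at most three waves is well understood. Bony \cite{Bo1} proved that two transversal conormal waves create no new front. Rauch and Reed \cite{RR2} found an example in which three waves do. Melrose and Ritter \cite{MR} and Bony \cite{Bo2} proved that three waves create at most one, the characteristic hypersurface emanating from their common intersection. S\'a Barreto and Wang \cite{SW}, extending work of M.~Beals \cite{Be2}, computed the principal symbol of the new wave for polynomial $f$ in two space dimensions, and showed that it is elliptic when $\p_u^3f\neq0$. S\'a Barreto \cite{SB} treated smooth $f$ in all dimensions. Without conormality there is no such control \cite{Be1}.

In $\R^4$ three waves meet along a spacelike curve. We call the union of the future null geodesics which leave a spacelike curve orthogonally its \emph{Mach cone}. Four waves thus suggest nine fronts: the $\Sigma_j$, four Mach cones, and the light cone with vertex $0$. This is the picture one sees in the fourth order term of the small amplitude expansion, which Kurylev, Lassas and Uhlmann \cite{KLU} introduced into inverse problems; see also \cite{LUW,SUW}. The analysis of four waves in those papers deals with individual terms of the expansion.

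For the solution itself, the new fronts may interact again. Repeated interactions were studied by Rauch and Reed \cite{RR1} for systems in one space dimension, and in analytic geometry Lebeau \cite{Le} bounded wave front sets from above by trees of interactions. To our knowledge, it was not known whether a transversal quadruple point creates only finitely many fronts, as an extension of the theorem of Melrose--Ritter and Bony would require. We show that this fails for every configuration.

Below, \emph{generic} means outside a set of first category. The function spaces are defined in Section \ref{spaces}, and Theorems \ref{thmdata} and \ref{thmcoef} give the precise microlocal statements.

\begin{theorem}\label{main}
There are spacelike curves $\Gamma_{n,i}$, $n\geq1$, $1\le i\le4$, which issue from $0$ in pairwise distinct directions and depend only on $g$ and the $\Sigma_j$, with the following property. In each of the two cases below, the singular support of $u$ contains the germ at $0$ of the Mach cone $\Q_{n,i}$ of every $\Gamma_{n,i}$.
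\begin{enumerate}[\rm(i)]
\item The function $f$ is arbitrary, and $v$ is generic among the $H^s$ conormal waves for which $u$ exists and $\p_u^3f(0,u(0))\neq0$.
\item The $v_j$ are arbitrary elliptic conormal waves of order $m<-\frac52$, and $f=\kappa P$. Here $P$ is a generic polynomial in $u$ of degree at most $D$, $D\geq3$, with $C^\infty$ coefficients, and $\kappa$ is almost any point of the interval around $0$ on which $u$ exists.
\end{enumerate}
In both cases, every $C^\infty$ function which vanishes on the singular support of $u$ near $0$ vanishes to infinite order at $0$. In particular, in no neighborhood of $0$ is the singular support contained in a finite union of closed $C^\infty$ hypersurfaces, Mach cones of spacelike curves through $0$, and the light cone.
\end{theorem}

Case (i) includes $f=\pm u^3$. Case (ii) includes piecewise smooth waves, such as $v_j=(t-\omega_j\cdot x)_+^2$ in Minkowski space. If the unit vectors $\omega_j$ form a regular tetrahedron, then
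\[
\Gamma_{n,4}=\Big\{x=-\frac{2n^2+1}{2n^2-1}\,t\,\omega_4,\ t>0\Big\}.
\]
In general, all but finitely many of the curves lie, near $0$, in the future of any given spacelike hypersurface through $0$. So infinitely many fronts are born at the instant of the interaction.

The proof iterates the mechanism of \cite{SW,SB}: a triple interaction produces a wave whose symbol is a nonzero multiple of the product of the incoming symbols. Two things have to be added. First, the iteration must never stop. In Section \ref{geom} we show that, in suitable coordinates on the sphere of null directions, it is periodic. This rests on the classical configuration of four equal circles in Johnson's theorem \cite{J}. Second, the $n$-th wave is very weak, and the other nonlinear terms must not cancel it. In Section \ref{sing} we isolate it by differentiating $u$ many times with respect to a parameter, in the spirit of \cite{KLU}, and then return to $u$ by interpolation.

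We do not determine the whole singular support. Some of the fronts are tangent to each other, and tangential interactions can create further singularities \cite{Ho}. Nor do we treat the case in which $f$ and $v$ are both prescribed.

\section{Spaces of Waves}\label{spaces}

We write $\Sigma_j=\{\phi_j=0\}$, where $\phi_j$ solves the eikonal equation and increases along future timelike curves. We take $\Omega$ so small that the $\phi_j$ are coordinates on a geodesically convex neighborhood of $\overline\Omega$. As in the normal form of \cite{SW}, $\square$ contains no term $\p_{\phi_j}^2$ in these coordinates.

Null vectors and covectors are always nonzero. Two of them are orthogonal only if they are parallel. Hence
\begin{equation}\label{null}
\text{the sum of two non-parallel null covectors is not null,}
\end{equation}
and three pairwise non-parallel null covectors are linearly independent.

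For $L=\square+c$, $c\in C^\infty$, let $E_L$ be the forward fundamental solution, and let $E_+=E_\square$. It maps $H^s_{\rm comp}$ to $H^{s+1}_\loc$, and $\supp E_LF\subset J^+(\supp F)$. By propagation of singularities, for compactly supported $F$,
\begin{equation}\label{prop}
\WF(E_LF)\subset\WF(F)\cup\{\text{forward null bicharacteristics from }\WF(F)\}.
\end{equation}

\subsection{Conormal Distributions}
A distribution is conormal to a submanifold $\{\psi=0\}$, $\psi=(\psi_1,\dots,\psi_k)$, if locally it has the form $\int_{\R^k}e^{i\theta\cdot\psi(y)}a(y,\theta)\,d\theta$ with $a\in S^m$; see \cite[\S18.2]{H}. By its \emph{order} we always mean the order $m$ of the symbol. It is elliptic where $|a|\geq c|\theta|^m$ for large $\theta$. If $k=1$ it lies in $H^s_\loc$ for $s<-m-\frac12$, and if also $m<-1$ its powers are conormal of order $m$ \cite{Pi}.

The next two propositions are the part of the triple interaction calculation of \cite{SW,SB,LUW} which we need.

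\begin{prop}\label{product}
Let $S_1,S_2,S_3$ be transversal characteristic hypersurfaces with intersection $\Gamma$. Let $w_j$ be conormal to $S_j$, of order $m<-1$ and with symbol $a_j$. Let $\la$ be a null covector which is conormal to no $S_j$. Then, microlocally near $\la$, $(w_1+w_2+w_3)^3$ is conormal to $\Gamma$, of order $3m$ and with symbol $6a_1a_2a_3$.
\end{prop}

\begin{proof}
Expand the cube. The wave front set of each term consists of sums of conormals of its factors. By \eqref{null}, only $6w_1w_2w_3$ can be singular at $\la$, and only if $\la=\sum\theta_jd\psi_j\in N^*\Gamma$ with all $\theta_j\ne0$. In a small cone around such a $\theta$, the product $a_1a_2a_3$ is a symbol of order $3m$.
\end{proof}

\begin{prop}[{\cite{MU}, \cite[Proposition 2.1]{GU}}]\label{flow}
Let $\Gamma$ be a spacelike curve and $\la_0\in N^*\Gamma$ a null covector. Let $\la$ be a later point of its bicharacteristic, and suppose that up to and including $\la$ the bicharacteristic meets $N^*\Gamma$ only at $\la_0$. Suppose also that near $\la$ the flow-out is the conormal bundle of a hypersurface $\Q$.

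Let $F$ be compactly supported, microlocally conormal to $\Gamma$ of order $m$ near $\la_0$, and microlocally smooth at the other points of the bicharacteristic up to and including $\la$. Then near $\la$, $E_LF$ is microlocally conormal to $\Q$ of order $m-\frac12$. Its principal symbol is that of $F$, transported along the bicharacteristics, times a nonvanishing factor homogeneous of degree $-\frac12$.
\end{prop}

\subsection{Incoming Waves}
Let $IH^s_\loc(\Sigma_j)$ be the space of distributions which remain in $H^s_\loc(\Omega)$ after any number of vector fields tangent to $\Sigma_j$ are applied. The quadruples of real solutions $v_j\in IH^s_\loc(\Sigma_j)$ of $\square v_j=0$ form a Fr\'echet space $\X^s$. We write $v$ both for a quadruple and for its sum.

\begin{lemma}\label{wp}
Let $s>2$. The smooth quadruples are dense in $\X^s$. The set of $v\in\X^s$ for which \eqref{eq} has a solution is open. The solution is unique, and it is a $C^\infty$ function of $v$, for the topology of $H^s_\loc$ on both sides. It is smooth if $v$ is smooth. If $f=\kappa P$ with $P$ polynomial in $u$, the solution exists for an open set of $\kappa\in\R$ containing $0$, and it extends holomorphically in $\kappa$ to a complex neighborhood of that set.
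\end{lemma}

\begin{proof}
Mollification gives smooth functions $w^l\to v_j$ in $IH^s_\loc(\Sigma_j)$. As $\square$ has no term $\p^2_{\phi_j}$, we have $\square w^l\to0$ in $IH_\loc^{s-1}(\Sigma_j)$. Split $\square w^l$ with a fixed cutoff in time, and apply the forward and backward fundamental solutions to the two parts. These gain one derivative on the conormal spaces, by the linear case of \cite{Bo1}. We obtain smooth functions $r^l\to0$ in $IH^s_\loc(\Sigma_j)$ with $\square(w^l-r^l)=0$. This proves the density.

The equation reads $u-E_+(\chi f(y,u))=v$. It suffices to solve it in $H^s(\Omega')$, where $\Omega'\Subset\Omega$ is a smooth domain containing $\supp\chi$. The left side is a $C^\infty$ map of $H^s(\Omega')$. Its differential is the identity plus a compact operator. The energy estimate for $\square$ plus a bounded potential shows that the differential is injective and that solutions are unique. The implicit function theorem gives the openness and the dependence on $v$ and $\kappa$. If $v$ is smooth, iterating the equation shows that $u$ is smooth.
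\end{proof}

\subsection{Pulses}
We shall use families $w=w_h$, $h\to0^+$, which are polynomially bounded in $h^{-1}$, and their semiclassical wave front sets $\WF_h$ in the fiberwise compactified cotangent bundle \cite[Appendix E]{DZ}. We write $w\equiv w'$ at $\la$ if $\la\notin\WF_h(w-w')$. Two standard facts are needed.
\begin{enumerate}
\item[(S1)] If $\WF_h(w)$ and $\WF_h(w')$ have no points at fiber infinity, neither has $\WF_h(ww')$. It is contained in their fiberwise sum.
\item[(S2)] Off the zero section, and including fiber infinity, \eqref{prop} holds for $\WF_h$.
\end{enumerate}
The first follows by localizing and convolving Fourier transforms. The second combines ellipticity and propagation of singularities for $h^2L$.

A \emph{pulse of size $\mu$} on a hypersurface $\{\psi=0\}$ is locally of the form
\begin{equation}\label{pulse}
h^{\mu-\frac12}\int_\R e^{i\theta\psi(y)/h}b_h(y,\theta)\,d\theta,
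\end{equation}
with $b_h$ bounded in $C_0^\infty(\Omega\times(\R\setminus0))$. We say that $w$ is an \emph{elliptic pulse of size $\mu$ at} $\la=(y_0,\theta_0d\psi)$, where $\psi(y_0)=0$, if $w\equiv\eqref{pulse}$ at $\la$ and $|b_h(y_0,\theta_0)|\geq c>0$. Let $A_h$ be a semiclassical operator of order zero, elliptic at $\la$ and with small microsupport. It multiplies the amplitude by its symbol, up to $O(h)$. So Plancherel's formula gives, for such $w$ and small $h$,
\begin{equation}\label{lower}
\|A_hw\|_{L^2}\geq c'h^\mu .
\end{equation}

\begin{lemma}\label{flowh}
In the geometric setting of Proposition \ref{flow}, let $\Gamma=\{\psi_1=\psi_2=\psi_3=0\}$ locally, $\la_0=(y_0,\theta_0\cdot d\psi)$, and
\[
G_h=h^{3\mu-\frac32}\int_{\R^3}e^{i\theta\cdot\psi/h}b_h(y,\theta)\,d\theta .
\]
Suppose $b_h$ is bounded in $C_0^\infty$, supported near $(y_0,\theta_0)$, and $|b_h(y_0,\theta_0)|\geq c>0$. Then $E_LG_h$ is an elliptic pulse of size $3\mu+\frac32$ at $\la$.
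\end{lemma}

\begin{proof}
Replacing $\theta$ by $h\theta$ shows that $G_h$ is a bounded family of conormal distributions of order $m=-3\mu-\frac32$. By the closed graph theorem, the map in Proposition \ref{flow} is continuous, and so is the remainder in the formula for the principal symbol. Thus near $\la$ the symbol of $E_LG_h$ is bounded in $S^{m-1/2}$, and its modulus at $\la/h$ is at least $c'h^{-m+1/2}$. Undoing the change of variable gives a pulse of size $-m$.
\end{proof}

\subsection{Products of Two Waves}
Two solutions of the wave equation cannot produce a new null direction, even if they are not conormal. This observation underlies the $3s$ theorem of Beals \cite{Be1,Be2}. We need a $C^\infty$ version with variable coefficients.

\begin{prop}\label{two}
Let $w_1,w_2\in H^s$, $s>2$, satisfy $\square w_j=0$ near $y_0$. Let $\zeta_0$ be a null covector at $y_0$ with $(y_0,\pm\zeta_0)\notin\WF(w_j)$ for $j=1,2$. Then $(y_0,\zeta_0)\notin\WF(w_1w_2)$.
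\end{prop}

\begin{proof}
For $\zeta$ near $\zeta_0$ choose affine coordinates $(t,x)$, centered at $y_0$ and depending smoothly on $\zeta$, with $dt=\zeta$. All bounds below are uniform in $\zeta$. The principal symbol of $\square$ is $c_0\tau^2+c_1(\xi)\tau+c_2(\xi)$, with coefficients depending on $(y,\zeta)$. At $(y_0,\zeta_0)$ we have $c_0=0$, and $c_1(\xi)$ is twice the scalar product of $(\tau,\xi)$ with $\zeta_0$. The set $\WF(w_j)$ consists of null covectors, and over $y_0$ none of them is parallel to $\zeta_0$. So there is $\delta>0$ such that, for $(y,\zeta)$ near $(y_0,\zeta_0)$,
\[
|c_1(\xi)|>3\delta|(\tau,\xi)|\quad\text{on }\WF(w_j).
\]
Shrinking the neighborhood makes $c_0$ as small as we wish. Where $|c_1|>\delta|\xi|$, the principal symbol then equals
\[
\big(c_1+c_0(\tau+\tau_*)\big)(\tau-\tau_*),\qquad
\tau_*=\frac{-2c_2}{c_1\big(1+\sqrt{1-4c_0c_2/c_1^2}\big)} .
\]
The root $\tau_*$ is simple and odd in $\xi$, and the first factor does not vanish on $\WF(w_j)$.

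Solving successively for the lower order terms, we write $\square=(c_0D_t+A')(D_t-A)+R$. Here $A,A',R$ are pseudodifferential operators in $x$ depending smoothly on $t$. The principal symbol of $A$ is $\tau_*$ times an even cutoff, and $R$ has order $-\infty$ where $|c_1|>2\delta|\xi|$. Since $\xi\neq0$ on $\WF(w_j)$, such operators act microlocally on $w_j$ \cite[\S18.1]{H}, and $w_j$ is a smooth function of $t$ with values in distributions in $x$. Ellipticity of the first factor gives $(D_t-A)w_j\in C^\infty$ near $y_0$.

Let $B(t,x,D_x)$ have order zero and kernel supported near $y_0$, and put $I_B(t)=\int (Bw_1)w_2\,dx$. This function is continuous, and
\[
D_tI_B=I_{B'}\mod C^\infty,\qquad B'=(D_tB)+BA+A^tB .
\]
The principal symbol of the transpose $A^t$ is minus that of $A$, so $B'$ again has order zero. Modulo an operator which is smoothing in $x$, its kernel is supported in the same neighborhood. By induction $I_B\in C^\infty$. Taking for $B$ a cutoff function $\varphi$, we find that the Fourier transform of $\varphi w_1w_2$ decays rapidly along $\R_+\zeta$, uniformly in $\zeta$.
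\end{proof}

\section{The Geometry near the Point of Quadruple Interaction}\label{geom}

We use normal coordinates centered at $0$, and write $\ip{\cdot}{\cdot}$ for the constant metric $g(0)$.

\subsection{The Tangent Configuration}
Choose linear coordinates $x=(\alpha,x',\beta)\in\R\times\R^2\times\R$ such that $\ip xx=|x'|^2-\alpha\beta$ and $\alpha,\beta\geq0$ on the future cone. For $\tau\geq0$ and $z\in\R^2$ put $X(\tau,z)=(-1,z,\tau^2-|z|^2)$. Then
\begin{equation}\label{X}
2\ip{X(\tau,z)}{X(\tilde\tau,\tilde z)}=\tau^2+\tilde\tau^2-|z-\tilde z|^2 .
\end{equation}

\begin{lemma}\label{ortho}
The coordinates can be chosen so that $T_0\Sigma_j=X(0,z_j)^\perp$, where for $i\neq j$
\[
|z_i+z_j|=1,\qquad 0<|z_i-z_j|<2,\qquad |2z_i|<3,\qquad |2z_i|\neq1 .
\]
\end{lemma}

\begin{proof}
The map $z\mapsto\R X(0,z)$ identifies $\R^2\cup\{\infty\}$ with the set of null lines. The orthochronous Lorentz group acts on it as the group generated by inversions and similarities. The four normals are linearly independent, so the corresponding points are distinct and do not lie on a circle or a line.

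Send the fourth point to $\infty$. The others form a triangle, and we may suppose that its inscribed circle is $|z|=2$, with points of contact $2e_1,2e_2,2e_3$. Inversion in this circle sends each vertex to the midpoint of the two adjacent points of contact. So the four points become $e_2+e_3$, $e_1+e_3$, $e_1+e_2$ and $0$. Translate them by $-\frac12(e_1+e_2+e_3)$.

Now every sum $z_i+z_j$, $i\ne j$, is one of the unit vectors $\pm e_k$. Up to sign, the differences $z_i-z_j$ are the six vectors $e_k\pm e_l$, $k<l$. They are nonzero and $|e_k+e_l|^2+|e_k-e_l|^2=4$, so they are shorter than $2$. The triangle inequality gives $|2z_i|<3$. If $|2z_i|=1$, all four points would lie on the unit circle centered at $-z_i$, which is impossible.
\end{proof}

Define
\begin{equation}\label{p}
p_{0,j}=X(0,z_j),\qquad p_{k,j}=\frac1k\,X\big(k,(-1)^kz_j\big),\quad k\geq1 .
\end{equation}
The vector $p_{0,j}$ is past null, so $d\phi_j(0)$ is a positive multiple of $\ip{\cdot}{p_{0,j}}$. For $k\geq1$ the $p_{k,j}$ are pairwise non-parallel unit spacelike vectors. As $k\to\infty$, $p_{k,j}/k$ tends to the future null vector $(0,0,1)$.

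\begin{lemma}\label{table}
Let $1\le k\le l$ and $(k,j)\neq(l,i)$. The vector $p_{l,i}-p_{k,j}$ is never past causal. It is timelike if $l\geq k+2$, and it is null if and only if $l=k+1$ and $i\neq j$. Moreover $\ip{p_{l,i}}{p_{0,j}}>0$ for all $i,j$ if $l\geq2$, and $\ip{p_{1,i}}{p_{0,j}}=0$ if and only if $i\neq j$.
\end{lemma}

\begin{proof}
For $0\le k\le l$ let $d=|(-1)^lz_i-(-1)^kz_j|^2-(l-k)^2$. By \eqref{X}, the square of $p_{l,i}-p_{k,j}$ is $d/(kl)$ if $k\geq1$, and $\ip{p_{l,i}}{p_{0,j}}=-d/(2l)$ if $k=0$. By Lemma \ref{ortho}, $d>0$ if $l=k$, and $d<0$ if $l\geq k+2$. If $l=k+1$, then $d=0$ exactly when $i\neq j$. Finally, for $l>k\ge1$ the $\alpha$-component of $p_{l,i}-p_{k,j}$ is positive.
\end{proof}

\subsection{The Mach Cones}
Let $\sigma(y,\tilde y)=g(\dot c,\dot c)$, where $c$ is the geodesic from $y$ to $\tilde y$ parametrized by $[0,1]$. This function is smooth, and by the Gauss lemma
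\begin{equation}\label{sigma}
\begin{gathered}
\sigma(y,0)=\ip yy,\qquad d_{\tilde y}\sigma(y,0)=-2\ip y\cdot,\\
\sigma(y,\tilde y)=\ip{y-\tilde y}{y-\tilde y}+O(|y|^3+|\tilde y|^3).
\end{gathered}
\end{equation}

Let $\gamma$ be a smooth curve on a short interval $(-\rho_0,\rho_0)$, with $\gamma(0)=0$ and $\gamma'(0)=p$ a unit spacelike vector. Put $\Gamma=\gamma((0,\rho_0))$. A \emph{generator} is an open future null half-geodesic which leaves $\Gamma$ orthogonally, and its initial point is its \emph{foot}. Let $\Q$ be the union of the generators. Let $\Lambda$ be the set of nonzero covectors tangent to them, where vectors and covectors are identified by $g$.

\begin{lemma}\label{mach}
Near $0$, $\Q$ is a characteristic hypersurface, disjoint from $\Gamma$ and from $I^+(\Gamma)$, and $\Lambda=N^*\Q\setminus0$. It is relatively open in the zero set of a smooth function
\[
\psi(y)=\ip yy-\ip yp^2+O(|y|^3).
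\]
Each $y\in\Q$ near $0$ lies on a single generator, and its foot $\gamma(\rho)$ satisfies
\begin{equation}\label{foot}
\ip yp=\rho\,(1+O(|y|)),\qquad\ip yy=\rho^2(1+O(|y|)).
\end{equation}
\end{lemma}

\begin{proof}
Let $S(\varrho)=\sigma(y,\gamma(\varrho))$. By \eqref{sigma}, $S''(\varrho)=2+O(|y|+|\varrho|)$. So $S$ is strictly convex and has a unique minimum point $\rho(y)=\ip yp+O(|y|^2)$, which depends smoothly on $y$. Put $\psi(y)=S(\rho(y))$.

The geodesic from $\gamma(\rho)$ to $y\neq\gamma(\rho)$ is null and orthogonal to $\gamma$ if and only if $S(\rho)=S'(\rho)=0$. Thus $y\in\Q$ if and only if $\psi(y)=0$, $\rho(y)>0$, and $y$ is strictly later than $\gamma(\rho(y))$. In that case $d\psi=d_y\sigma$ is a null covector tangent to the generator, and $S\geq0$, so $y\notin I^+(\Gamma)$. If $y\in\Gamma$, then $\gamma(\rho(y))=y$, so $y\notin\Q$. Taylor's formula at the double zero $\rho$, together with $S(0)=\ip yy$ and $S'(0)=-2\ip yp$, gives \eqref{foot}.
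\end{proof}

We shall use the following consequence repeatedly. If a point $y\to0$ lies on two such cones, with directions $p$ and $\tilde p$, then by \eqref{foot} the parameters of its two feet tend to zero and their ratio tends to one. By \eqref{sigma}, the feet are then timelike or spacelike separated whenever $p-\tilde p$ is timelike or spacelike.

Put $\Q_{0,j}=\Sigma_j$ and $\Lambda_{0,j}=N^*\Sigma_j\setminus0$. The generators of $\Sigma_j$ are the null geodesics which it contains. We call $\Q_{k,j}$ a \emph{front of generation $k$}.

\begin{prop}\label{cascade}
There are curves $\gamma_{k,i}$ as above, $k\geq1$, with $\gamma_{k,i}'(0)=p_{k,i}$ and associated sets $\Gamma_{k,i}$, $\Q_{k,i}$, $\Lambda_{k,i}$, which have the following property. For each $n$, in any sufficiently small diamond $\Omega_n$ around $0$, the fronts of generation at most $n$ satisfy:
\begin{enumerate}[\rm(a)]
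\item For $1\le k\le n$, $\Gamma_{k,i}$ lies in the three fronts $\Q_{k-1,j}$, $j\neq i$, which are transversal along it. It meets no other front.
\item If three fronts pass through $y$ with distinct tangent spaces, then either all three have generation zero, or they are the $\Q_{k,j}$, $j\ne i$, for some $k\geq1$ and $i$, and $y\in\Gamma_{k+1,i}$.
\item A covector in $\Lambda_{k,i}$, $k\geq1$, belongs to another $\Lambda_{l,j}$ with $l\le k$ if and only if its generator is the continuation of one of the three generators which arrive at its foot.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that generation $k$ has been constructed, with functions $\psi_{k,j}$ as in Lemma \ref{mach}. For $(\eps,x)$ near $(0,p_{k+1,i})$ consider the smooth system
\begin{equation}\label{ift}
\ip xx=1,\qquad\eps^{-2}\psi_{k,j}(\eps x)=0,\quad j\neq i .
\end{equation}
If $k=0$, use $\eps^{-1}\phi_j(\eps x)$ instead. By Lemma \ref{table}, $(0,p_{k+1,i})$ is a solution. There the gradients of the last three equations are nonzero multiples of $p_{k+1,i}-p_{k,j}$, or of $p_{0,j}$ if $k=0$. These are pairwise non-parallel null vectors orthogonal to $p_{k+1,i}$, so all four gradients are independent. The implicit function theorem gives a locally unique solution $x(\eps)$, and we set $\gamma_{k+1,i}(\eps)=\eps x(\eps)$. For small $\eps>0$, the criterion in the proof of Lemma \ref{mach} shows that this point lies on the three fronts, and they are transversal there.

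Suppose that points of $\Gamma_{k,i}$ tending to $0$ lie on $\Q_{l,j}$. Then $(l,j)\ne(k,i)$ by Lemma \ref{mach}. If $l\geq1$, then $p_{k,i}-p_{l,j}$ is future null by \eqref{foot} and \eqref{sigma}. If $l=0$, then $\ip{p_{k,i}}{p_{0,j}}=0$. In both cases $l=k-1$ and $j\neq i$. This proves (a).

We prove (b) in three steps. First, $\Q_{k,j}$ and $\Q_{l,i}$ are disjoint near $0$ if $l\geq k+2$. Indeed, by Lemma \ref{table} the foot on $\Gamma_{l,i}$ of a common point would lie in $I^+(\Gamma_{k,j})$, or in $\{\phi_j>0\}$ if $k=0$. The same would then hold for the common point, which is impossible.

Second, for $i\neq j$ the fronts $\Q_{k,j}$ and $\Q_{k+1,i}$ are tangent wherever they meet near $0$. Let $y$ be a common point and let $\tilde y\in\Gamma_{k+1,i}$ be its foot. Follow the generator of $\Q_{k,j}$ up to $\tilde y$, and then the geodesic from $\tilde y$ to $y$. If this path had a corner, $y$ would lie in $I^+(\Gamma_{k,j})$, or in $I^+(\Sigma_j)$ if $k=0$, and hence not on $\Q_{k,j}$. So the two generators have the same direction at $y$.

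These two steps show that three fronts as in (b) have the same generation $k$. For otherwise two of them would have one generation and the third an adjacent one, and the third would be tangent to one of the first two.

Third, let $k\geq1$ and let $y\to0$ along a sequence in $\bigcap_{j\neq i}\Q_{k,j}$. Put $\eps=\ip yy^{1/2}$, $x=y/\eps$ and $p=p_{k+1,i}$. By \eqref{foot},
\[
\ip xx=1,\qquad\ip x{p_{k,j}}\to1=\ip p{p_{k,j}},\quad j\neq i .
\]
The vectors $p$ and $p_{k,j}$, $j\ne i$, form a basis. Define $\nu$ by $\ip\nu{p_{k,j}}=0$ and $\ip\nu p=1$. Then $x=p+\vartheta\nu+o(1)$ for some $\vartheta\in\R$, and
\[
\ip\nu\nu\vartheta^2+(2+o(1))\vartheta=o(1).
\]
Hence $\vartheta$ is bounded. If $k=1$, then $\nu$ is parallel to the null vector $p_{0,i}$, so $\vartheta\to0$. If $k\geq2$, the line $p+\R\nu$ contains at most two unit vectors, and these are $p$ and $p_{k-1,i}$. The second is not a limit point of $x$, because $p_{k-1,i}-p_{k,j}$ is past directed, whereas $y$ is later than its feet. So $x\to p$. By uniqueness in \eqref{ift}, eventually $y\in\Gamma_{k+1,i}$. This proves (b).

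In (c) the condition is clearly sufficient. Conversely, let a covector near $0$ belong to $\Lambda_{k,i}$ and to another $\Lambda_{l,j}$ with $l\le k$. If $l\geq1$, its two feet lie on one null geodesic. So $p_{k,i}-p_{l,j}$ is null, $l=k-1$, $j\neq i$, and the foot on $\Gamma_{l,j}$ is the earlier one. If $l=0$, the whole geodesic lies in $\Sigma_j$, and (a) applied to the foot gives $k=1$ and $j\neq i$.
\end{proof}

\subsection{Ancestors}\label{anc}
Fix $n$. Call $\la\in\Lambda_{k,i}$ \emph{regular} if it belongs to no other $\Lambda_{l,j}$ with $l\le k$. By (c), this excludes only three generators at each foot, so regular covectors are dense.

Let $\la\in\Lambda_{k,i}$ be regular, $k\geq1$. Follow its bicharacteristic back to $(y,\eta)\in N^*\Gamma_{k,i}$. By (a) we can write, in a unique way,
\begin{equation}\label{parents}
\eta=\sum_{j\neq i}\eta_j,\qquad\eta_j\in N_y^*\Q_{k-1,j}.
\end{equation}
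By \eqref{null} and (c), all three $\eta_j$ are nonzero. We call the $(y,\eta_j)$ the \emph{parents} of $\la$. They are regular by (a).

Given a regular $\la$ of generation $n$, put $\T_n=\{\la\}$, and let $\T_{k-1}$ be the set of parents of elements of $\T_k$. For $1\le k\le n$ let $Y_k$ be the finite set of feet of elements of $\T_k$. As the base point of $\la$ tends to $0$, \eqref{foot} shows that all these feet tend to $0$ and that the ratios of their parameters tend to one. So by Lemma \ref{table} there is a neighborhood $\mathcal O_n\subset\Omega_n$ of $0$ such that, for $\la$ over $\mathcal O_n$, all the $Y_k$ lie in $\Omega_n$ and
\begin{equation}\label{causal}
Y_k\cap J^+(Y_l)=\emptyset\ \text{ if }k<l,\qquad Y_l\subset I^+(y)\ \text{ if }y\in Y_k\text{ and } l\geq k+2 .
\end{equation}

\section{Singularities on the Successive Cones}\label{sing}

We choose $\Omega_n$ so that $\chi=1$ on it. For each $n$, fix a countable dense set of regular covectors $\la$ of generation $n$ over $\mathcal O_n$. For each such $\la$, fix a sequence of pseudodifferential operators $A$ of order zero, with compactly supported kernels, which are elliptic at $\la$ and whose microsupports shrink to $\R_+\la$. We call $(\la,A)$ a \emph{test pair}. Wave front sets are closed, so it suffices to show that $Au$ is singular for these countably many pairs.

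\subsection{A Fixed Nonlinearity}

\begin{theorem}\label{thmdata}
Let $f\in C^\infty(\Omega\times\R)$ and $s>2$. Let $\U\subset\X^s$ be the open set of $v$ for which \eqref{eq} has a solution with $\p_u^3f(0,u(0))\neq0$. Put
\[
s_n=3^n\Big(s+\frac34\Big)-\frac34 .
\]
For generic $v\in\U$ the following holds. For every $n\geq1$ there is a neighborhood of $0$ over which $u$ is not microlocally in $H^r$ at any point of $\bigcup_i\Lambda_{n,i}$, for any $r>s_n$.
\end{theorem}

\begin{proof}
Fix a test pair $(\la,A)$ of generation $n$, and numbers $r>s_n$ and $R>0$. Let $\U_\la$ be the open set of $v\in\U$ such that $\p_u^3f(y,u(y))\neq0$ on $\bigcup_kY_k$. We claim that the relatively closed set
\begin{equation}\label{bad}
\{v\in\U_\la:\ \|Au\|_{H^r}\le R\}
\end{equation}
has no interior. The theorem follows on removing these sets for all test pairs and all rational $r$ and $R$, because a given $v\in\U$ lies in $\U_\la$ whenever $\la$ has generation $n$ and lies over a point close enough to $0$.

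Suppose that \eqref{bad} has an interior point. By Lemma \ref{wp} it has a smooth one, $v^0$, with smooth solution $u^0$. Put
\[
f_l=\frac1{l!}\,\chi\,\p_u^lf(y,u^0),\qquad L=\square-f_1 .
\]

Consider the generator of $\Sigma_j$ through a point $y\in Y_1\cap\Gamma_{1,i}$, $j\ne i$. It contains no other point at which three of the incoming hypersurfaces meet. Indeed, such a point lies on some $\Sigma_l$ with $l\neq i,j$, as does $y$, and $\phi_l$ is strictly monotone along the generator. By compactness, these finitely many generators have closed neighborhoods $Z_j\subset\Sigma_j$, which are unions of generators, such that
\begin{equation}\label{Z}
\text{every triple point in }Z_j\cap\supp\chi\text{ lies in }\Omega_n\cap\textstyle\bigcup_i\Gamma_{1,i}.
\end{equation}

Geometric optics with the phases $\theta\phi_j$ gives four real solutions of the equation $\square V=0$ which, up to $O(h^\infty)$, are pulses of size $s$ on the $\Sigma_j$. We choose their amplitudes so that their wave front sets lie over the $Z_j$ and so that they are elliptic at the points of $\T_0$. They form a bounded family $V_h$ in $\X^s$. Let $u_N$ be the $N$-th Taylor coefficient at $\eps=0$ of the solution with incoming wave $v^0+\eps V_h$.

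We have $Lu_1=0$, and $u_1=V_h$ outside $J^+(\supp\chi)$. The potential $f_1$ does not enter the first transport equation. So $u_1$ is also a sum of four pulses over the $Z_j$, with the same leading amplitudes as $V_h$. For $N\geq2$,
\begin{equation}\label{rec}
u_N=E_LF_N,\qquad F_N=\sum_{l\geq2}f_l\sum_{\substack{N_1+\dots+N_l=N\\ N_a\geq1}}u_{N_1}\cdots u_{N_l}.
\end{equation}

An \emph{admissible sum} at $y$ is a finite, possibly empty, sum of covectors of two kinds. A covector in $\Lambda_{0,j}$ is allowed if $y\in Z_j$, and has weight $1$. A covector in $\Lambda_{k,j}$, $1\le k\le n$, is allowed if $y\in\Omega_n$, and has weight $3^k$. Suppose that $y\in\supp\chi$ and that a null covector $\eta$ is an admissible sum at $y$ of total weight at most $N\le3^n$. Then
\begin{equation}\label{alt}
\begin{gathered}
\text{either $\eta$ is parallel to one of the summands,}\\
\text{or }y\in\Omega_n\text{ and }(y,\eta)\in N^*\Gamma_{k,i}\text{ for some $i$ and some $k$ with }3^k\le N .
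\end{gathered}
\end{equation}
Indeed, if the summands have at most two directions, the first alternative holds by \eqref{null}. Otherwise, Proposition \ref{cascade}(b) and \eqref{Z} show that $y\in\Gamma_{k,i}\cap\Omega_n$ and that three summands have weight $3^{k-1}$. By (a), all the summands are then conormal to $\Gamma_{k,i}$.

\begin{lemma}\label{upper}
Let $N\le3^n$. Over $I^-(\Omega_n)$, the set $\WF_h(u_N)$ has no points at fiber infinity and consists of admissible sums of total weight at most $N$. For $N\ge2$ the same holds for $F_N$, and there every summand has weight less than $N$.
\end{lemma}

\begin{proof}
This is clear for $u_1$. The statement for $F_N$ follows from (S1) and the statement for $u_1,\dots,u_{N-1}$. Now apply (S2). It gives no points at fiber infinity, and the zero covector is the empty sum. So it remains to consider the forward bicharacteristic of a null covector in $\WF_h(F_N)$. By \eqref{alt}, it lies in $\Lambda_{0,j}$ over $Z_j$, or it starts over $\Omega_n$ and lies in some $\Lambda_{k,j}$ with $3^k\le N$. In the second case it remains over $\Omega_n$ as long as it is over $I^-(\Omega_n)$, because $\Omega_n$ is a diamond.
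\end{proof}

\begin{lemma}\label{ell}
For $0\le k\le n$, the family $u_{3^k}$ is an elliptic pulse of size $s_k$ at every point of $\T_k$.
\end{lemma}

\begin{proof}
This holds for $k=0$. Let $k\geq1$ and $\la'\in\T_k\cap\Lambda_{k,i}$, and put $M=3^{k-1}$. Let $(y,\eta)$ and $\eta_j$ be as in \eqref{parents}, and number the three parents $1,2,3$.

By (a) and Lemma \ref{upper}, a point of $\WF_h(u_N)$ over $y$ is a combination of at most $\lfloor N/M\rfloor$ of the $\eta_j$. All three are needed to obtain $\eta$. So a term of $F_{3M}$ in \eqref{rec} can be singular at $(y,\eta)$ only if every $N_a$ is a multiple of $M$. The same reasoning applies to $F_{2M}$. Therefore
\begin{align*}
F_{3M}&\equiv f_3u_M^3+2f_2u_Mu_{2M}&&\text{at }(y,\eta),\\
F_{2M}&\equiv f_2u_M^2&&\text{at }(y,\eta_a+\eta_b),\ a\neq b .
\end{align*}
Since the decomposition \eqref{parents} is unique, (S1) shows that only the microlocal germs of $u_M$ at the $(y,\eta_j)$, and of $u_{2M}$ at the $(y,\eta_a+\eta_b)$, matter in these products.

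By induction $u_M\equiv w_j$ at $(y,\eta_j)$, where $w_j$ is an elliptic pulse of size $s_{k-1}$ with phase $\theta_j\psi_j$ and amplitude $b_j$. By \eqref{null}, $h^2L$ is elliptic at $(y,\eta_a+\eta_b)$. So there $u_{2M}\equiv2h^2Q_h(f_2w_aw_b)$, where $Q_h$ is a microlocal parametrix of $h^2L$. This is an oscillatory integral of the same form as $w_aw_b$, with an extra factor $h^2$. It follows that at $(y,\eta)$
\[
F_{3M}\equiv G_h=h^{3s_{k-1}-\frac32}\int_{\R^3}e^{i\theta\cdot\psi/h}\big(6f_3b_1b_2b_3+O(h^2)\big)\,d\theta ,
\]
where the amplitude is cut off near the point corresponding to $(y,\eta)$. It is elliptic there, because $f_3\neq0$ on $Y_k$.

Let $(\tilde y,\tilde\eta)\in\WF_h(F_{3M})$ lie on the bicharacteristic of $\la'$, not later than $\la'$. The first alternative in \eqref{alt} would put $\la'$ in some $\Lambda_{l,j}$ with $l<k$, contrary to regularity. So $(\tilde y,\tilde\eta)\in N^*\Gamma_{l,j}$ with $l\le k$. By (a), $\tilde y$ is not the base point of $\la'$, and hence $\la'\in\Lambda_{l,j}$. Regularity and the uniqueness of the foot give $(\tilde y,\tilde\eta)=(y,\eta)$.

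Thus $\WF_h(F_{3M}-G_h)$ misses the bicharacteristic up to and including $\la'$. By (S2), $u_{3M}\equiv E_LG_h$ at $\la'$. Lemma \ref{flowh} completes the induction, since $s_k=3s_{k-1}+\frac32$.
\end{proof}

We return to the proof of the theorem. Let $A_h$ be as in \eqref{lower}, with microsupport close to $\la$. Let $\Phi_h(\eps)\in L^2$ be $A_h$ applied to the solution with incoming wave $v^0+\eps V_h$. As $V_h$ is bounded in $\X^s$, this wave belongs to \eqref{bad} for all $h$ and all $\eps$ in a fixed interval around $0$. Since $A$ is elliptic on the microsupport of $A_h$, we get $\|\Phi_h(\eps)\|\le Ch^r$ on that interval. By Lemma \ref{wp}, for every $K$ we also have $\|\Phi_h^{(K)}(\eps)\|\le C_K$ on an interval around $0$ which is independent of $h$.

Let $N=3^n<K$. Taylor's formula at $K$ points with spacing $\delta=h^{r/K}$ gives
\[
N!\,\|A_hu_N\|=\|\Phi_h^{(N)}(0)\|\le C\big(\delta^{-N}h^r+\delta^{K-N}\big)=2Ch^{r(1-N/K)} .
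\]
By Lemma \ref{ell} and \eqref{lower}, the left side is at least $ch^{s_n}$. Since $r>s_n$, this is a contradiction for large $K$.
\end{proof}

\subsection{Fixed Incoming Waves}
Generic elements of $\X^s$ need not have classical symbols. We now prescribe the waves and vary the nonlinearity instead. Fix $D\geq3$, and let $\mathcal P$ be the Fr\'echet space of real polynomials in $u$ of degree at most $D$ with coefficients in $C^\infty(\Omega)$.

\begin{theorem}\label{thmcoef}
Let $v_j$, $1\le j\le4$, be real solutions of $\square v_j=0$ which are conormal to $\Sigma_j$, of order $m<-\frac52$, and elliptic near $0$. For $P\in\mathcal P$, let $I_P$ be the largest open interval containing $0$ on which \eqref{eq} with $f=\kappa P$ has a solution $u_\kappa$. For generic $P$ and almost every $\kappa\in I_P$ the following holds. For every $n\ge1$, the set $\WF(u_\kappa)$ contains $\bigcup_i\Lambda_{n,i}$ over a neighborhood of $0$.
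\end{theorem}

\begin{proof}
Fix $s\in(2,-m-\frac12)$, and choose the $\Omega_n$ so that the $v_j$ are elliptic on them. By Lemma \ref{wp}, $u_\kappa=\sum_M\kappa^MU_M(P)$ for small $\kappa$. Iterating the equation shows that $U_M:\mathcal P\to H^s_\loc$ is a continuous homogeneous polynomial of degree $M$.

\begin{lemma}\label{trees}
Let $\la$ be a regular covector of generation $n$ over $\mathcal O_n$, and let $M=(3^n-1)/2$. Then $\la\in\WF(U_M(P))$ for some $P\in\mathcal P$.
\end{lemma}

\begin{proof}
Let $B_k\subset\Omega_n$ be small neighborhoods of the $Y_k$, and let $a_k\in C_0^\infty(B_k)$ equal one on $Y_k$. Call a null geodesic \emph{$k$-free} if it misses $B_l$ for all $l<k$ and is contained in no $\Sigma_j$. If the $B_k$ are small enough, then:
\begin{enumerate}[(1)]
\item $B_k\cap J^+(B_l)=\emptyset$ for $k<l$;
\item for $1\le k<n$, every null geodesic which meets $B_{k+1}$ is $k$-free;
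\item the geodesic of $\la$ is $n$-free.
\end{enumerate}
The first two follow from \eqref{causal} and (a). For the third we also use that $\la$ is regular, so that its geodesic misses $Y_{n-1}$ and lies in no $\Sigma_j$. Define
\[
W_0=v,\qquad W_k=E_+(a_kW_{k-1}^3).
\]

We first show that the $B_k$ can be shrunk successively so that $\la\in\WF(W_n)$. Put $m_0=m$ and $m_k=3m_{k-1}-\frac12$. The induction hypothesis is that, near each point of $Y_k$, $W_{k-1}$ is a sum of three elliptic conormal distributions of order $m_{k-1}$, one for each front through the point. This holds for $k=1$. Given it for $k$, take $B_k$ inside the set where it is valid.

Let $\la'$ be a null covector over $Y_{k+1}$ if $k<n$, and let $\la'=\la$ if $k=n$. By (a), or by regularity, $\la'$ lies in no $\Lambda_{k-1,j}$. Hence neither does any earlier point of its bicharacteristic. By Proposition \ref{product}, on this part of the bicharacteristic $a_kW_{k-1}^3$ can be singular only at points of $\bigcup_jN^*\Gamma_{k,j}$. So $\la'\notin\WF(W_k)$ unless $\la'\in\Lambda_{k,j}$ for some $j$. In that case $\la'$ is regular, there is exactly one such point, and it lies over $Y_k$. Propositions \ref{product} and \ref{flow} then show that near $\la'$, $W_k$ is an elliptic conormal distribution of order $m_k$. Since $\square W_k=0$ near $Y_{k+1}$, no other covectors have to be considered. This completes the induction.

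Now take $P=(\sum_kt_ka_k)u^3$. Then $U_M(P)$ is a polynomial in $t$, and it suffices to show that the coefficient of $\prod_kt_k^{3^{n-k}}$ is singular at $\la$. This coefficient is $\sum_Tu_T$. The sum runs over the ordered ternary trees whose internal vertices carry labels, with exactly $3^{n-k}$ vertices labelled $k$. For a leaf, $u_T=v$. If the root has label $k$ and its subtrees are $T_1,T_2,T_3$, then
\[
u_T=E_+(a_ku_{T_1}u_{T_2}u_{T_3}).
\]
The complete tree, in which all vertices at depth $n-k$ have label $k$, gives $W_n$. We claim that no other tree is singular at $\la$.

Let $\la\in\WF(u_T)$. By (1), the label of a vertex is at least as large as those of its children, since otherwise $u_T=0$. Call a subtree $S$ \emph{$k$-active} if $\WF(u_S)$ contains a covector tangent to a $k$-free geodesic. By \eqref{prop},
\begin{equation}\label{active}
\text{leaves, and subtrees with root label less than $k$, are not $k$-active.}
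\end{equation}
We prove by descending induction on $k$ that $T$ has $3^{n-k}$ vertices at depth $n-k$, all labelled $k$, and that the subtrees rooted at them are $k$-active. For $k=n$ this follows from (3) and \eqref{active}.

Assume it for $k$. Let $S$ be one of these subtrees, with branches $S_1,S_2,S_3$. All the vertices labelled $k$ have been used, so each $S_a$ is a leaf or has root label less than $k$. Hence $S_a$ is not $k$-active, and $\square u_{S_a}=0$ in $B_k$. Since $S$ is $k$-active, \eqref{prop} shows that $u_{S_1}u_{S_2}u_{S_3}$ is singular, over some $y\in B_k$, at a covector tangent to a $k$-free geodesic. By Proposition \ref{two} this would be impossible if one of the factors were smooth near $y$. So each factor is singular at some null covector over $y$.

If $k\geq2$, it follows from (2) that each $S_a$ is $(k-1)$-active. By \eqref{active} its root has label $k-1$. This completes the induction. All internal vertices are now accounted for, so $T$ is the complete tree.
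\end{proof}

Fix a test pair $(\la,A)$ and let $M$ be as in the lemma. There are $P_0\in\mathcal P$ and $r$ such that $AU_M(P_0)\notin H^r$. The closed sets $\{P:\|AU_M(P)\|_{H^r}\le R\}$ have no interior. For otherwise Lagrange interpolation, on the line joining an interior point to $P_0$, would give $AU_M(P_0)\in H^r$. Thus for generic $P$ we have $AU_M(P)\notin C^\infty$ for every test pair.

Fix such a $P$ and a test pair. Suppose that $Au_\kappa\in C^\infty$ for $\kappa$ in a subset of $I_P$ of positive measure. Let $\Delta_l$ be the Littlewood--Paley cutoff to frequencies of size $2^l$. On a connected complex neighborhood of $I_P$, the functions
\[
\varphi_l(\kappa)=l^{-1}\log\|\Delta_lAu_\kappa\|_{L^2}
\]
are subharmonic and locally uniformly bounded above. By Egorov's theorem they tend to $-\infty$ uniformly on a compact subset of $\R$ of positive length. Such a set is not polar, so by the two-constants theorem \cite{Ra} they tend to $-\infty$ locally uniformly. Cauchy's inequalities at $\kappa=0$ now show that $\|\Delta_lAU_M(P)\|_{L^2}$ decays faster than any power of $2^{-l}$. So $AU_M(P)\in C^\infty$, a contradiction. There are only countably many test pairs, and the theorem follows.
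\end{proof}

It remains to deduce Theorem \ref{main}. The curves are those of Proposition \ref{cascade}, and cases (i) and (ii) follow from Theorems \ref{thmdata} and \ref{thmcoef}. Let $F$ be a smooth function which vanishes on the singular support of $u$ near $0$. Suppose that its Taylor series at $0$ has a first nonzero homogeneous term $F_d$. Let $p=p_{n,i}$, and let $\ell$ be a future null vector orthogonal to $p$. For small $\eps>0$ there are points of $\Q_{n,i}$ of the form $\eps(p+\ell)+O(\eps^2)$. Hence $F_d(p+\ell)=0$, and $F_d$ vanishes on an open subset of the smooth part of the quadric
\[
\ip xx-\ip xp^2=0 .
\]
This quadratic form has rank three, so it is irreducible and divides $F_d$. Its kernel is $\R p$, so different $p_{n,i}$ give non-proportional forms. Then $F_d$ has infinitely many distinct irreducible factors, which is impossible.

Finally, a closed smooth hypersurface, the light cone and, by Lemma \ref{mach}, the Mach cone of a spacelike curve through $0$ each lie, near $0$, in the zero set of a smooth function which does not vanish to infinite order at $0$. So does any finite union of them. This proves Theorem \ref{main}.

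\end{document}
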